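# Generalized hydrodynamics and Newton's law for dark solitons in the trapped Gross–Pitaevskii equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional defocusing Gross–Pitaevskii equation with an external potential $V$ in the Thomas–Fermi (semiclassical) limit. For arbitrary data of bounded mass and energy, and for all times, we prove that every limit of the local density of states of the Lax operator solves the kinetic equation of generalized hydrodynamics, with its force term. At the next order we prove the law $\ddot X=-\frac12V'(X)$ for any finite number of dark solitons, of any depth, through collisions, and in the presence of radiation of comparable energy. In a harmonic trap of frequency $\Omega$, the solitons keep their shape and oscillate with frequency $\Omega/\sqrt2$ for polynomially many periods. Both results follow from one exact virial identity for the transfer matrix.

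## 1. Introduction

We consider the limit $\varepsilon\to0$ of
$$
i\varepsilon u_t+\tfrac{\varepsilon^2}{2}u_{xx}=(V(x)+|u|^2)u,\qquad x\in\mathbb R. \tag{1.1}
$$
Throughout, $V\ge0$ is smooth and its derivatives of order at least two are bounded. Initial data are Schwartz functions. The solutions are then global, remain Schwartz, and conserve mass and energy [Ca2]. The smoothness of the data is used only qualitatively.

### 1.1 Previous results

For $V=x^2$, Pelinovsky [P] constructed the stationary states with one and two dark solitons near the centre of the Thomas–Fermi cloud. They are the equilibria of a soliton dynamics derived formally in [CPK]. Two dynamical questions lie behind that work.

**How do dark solitons move in a trap?** Busch and Anglin [BA] and Konotop and Pitaevskii [KP] predicted $\ddot X=-\frac12V'(X)$. For bright solitons Newton's law is a theorem [BJ]. For dark solitons there is a stability theory when $V=0$; see [BGS]. The closest dynamical result is that of Holmer and Malik [HM]. They treat one gray soliton, up to times of order $\log(1/\varepsilon)$, for a different equation in which the external field couples to the momentum density and the background stays constant.

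**What is the macroscopic dynamics when there are of order $1/\varepsilon$ excitations?** Before wave breaking, WKB data follow the Euler equations [G, Ca1]. Beyond breaking, Jin, Levermore and McLaughlin [JLM] found the weak limit for $V=0$ by inverse scattering, for reflectionless approximations of WKB data. That method is unavailable in a trap.

The predicted general answer is El's kinetic equation [E], or generalized hydrodynamics [CDY, BCDF], with the force term of [DY]. See [DBDM] for the classical Schrödinger field. Such equations have been derived for hard rods [BDS], the box-ball system [CS], and recently the Toda lattice [A, T]. For a step towards a derivation for KdV, see [D].

I know of no proof of either prediction for (1.1). This paper proves both.

### 1.2 The kinetic equation

Let $L(t)$ be the Zakharov–Shabat operator [ZS]. Define its local density of states $\nu_t^\varepsilon$, a positive measure on the $(x,\lambda)$-plane, by
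$$
L=\begin{pmatrix} i\varepsilon\partial_x&-i\bar u\\ iu&-i\varepsilon\partial_x\end{pmatrix},\qquad \int\varphi(x)f(\lambda)\,d\nu_t^\varepsilon=\operatorname{Tr}\big(\varphi f(L(t))\big).
$$

Let $\mathcal A$ be the set of real $\gamma\in L^\infty(\mathbb R)$ whose Poisson integral $P\gamma(\lambda+i\eta)$ tends to $0$ as $\eta\to\infty$. Pointwise values of $\gamma$ mean vertical limits of $P\gamma$. We write $|\partial_\lambda|\gamma$ for the distributional boundary value of $-\partial_\eta P\gamma$.

**Definition.** A Radon measure $n\ge0$ on $\mathbb R$ is *admissible* if
$$
\pi n=1-|\partial_\lambda|\gamma\quad\text{for some } 0\le\gamma\in\mathcal A. \tag{1.2}
$$
A function $v\in L^1_{\rm loc}(n)$ is an *effective velocity* of $n$ if, for some $\sigma\in\mathcal A$,
$$
\pi vn=2\lambda-|\partial_\lambda|\sigma,\qquad \sigma=v\gamma\quad n\text{-a.e.} \tag{1.3}
$$

For smooth functions with $n>0$, (1.3) is the collision rate ansatz
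$$
v(\lambda)=2\lambda+\frac1\pi\,{\rm p.v.}\!\int\frac{\gamma(\mu)\,(v(\mu)-v(\lambda))}{(\lambda-\mu)^2}\,d\mu .
$$

**Theorem 1.**

(a) *An admissible measure $n$ determines $\gamma$, and admits at most one pair $(v,\sigma)$ satisfying (1.3).*

(b) *Let $u_\varepsilon$, $\varepsilon\to0$, be solutions of (1.1) with*
$$
\sup_\varepsilon\int\big(\varepsilon^2|\partial_xu_\varepsilon|^2+|u_\varepsilon|^4+(1+V)|u_\varepsilon|^2\big)\,dx\,\Big|_{t=0}<\infty .
$$
*Along a subsequence, $\varepsilon\nu_t^\varepsilon$ converges vaguely, locally uniformly in $t\in\mathbb R$. Every such limit has the form $n(t,x,d\lambda)\,dx$. For almost every $(t,x)$, the measure $n(t,x,\cdot)$ is admissible and has an effective velocity $v[n]$, and*
$$
\partial_tn+\partial_x\big(v[n]\,n\big)-\tfrac12V'(x)\,\partial_\lambda n=0\quad\text{in }\mathcal D'(\mathbb R^3). \tag{1.4}
$$
*Moreover $\partial_t\gamma+\partial_x\sigma-\frac12V'\partial_\lambda\gamma=0$, and $|u_\varepsilon|^2\rightharpoonup\frac2\pi\int\gamma\,d\lambda$.*

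By (a), equation (1.4) is closed. No randomness, local equilibrium or spectral condition is assumed. I do not prove uniqueness for the Cauchy problem of (1.4), which is why the convergence is along subsequences.

### 1.3 Newton's law

Now suppose $V\to\infty$ at infinity and $\min V<1$. Let $\rho=(1-V)_+$ be the Thomas–Fermi density. The quantity
$$
\mathcal E_\varepsilon(u)=\frac1{2\varepsilon}\int\Big(\varepsilon^2|u_x|^2+(|u|^2-\rho)^2+2(V-1)_+|u|^2\Big)dx
$$
is conserved. Its positive minimizer is the ground state $G_\varepsilon$. Testing with $\min(\sqrt\rho,\varepsilon^{-1/3}\rho)$ gives $\mathcal E_\varepsilon(G_\varepsilon)=O(\varepsilon^{1/3})$.

Let $\Phi_t$ be the flow of
$$
\dot X=\lambda,\qquad\dot\lambda=-\tfrac12V'(X).
$$
It preserves the region $\mathcal G=\{\lambda^2+V(x)<1\}$ and the function $\kappa(x,\lambda)=\sqrt{\rho(x)-\lambda^2}$ on it. The dark soliton with parameters $(X,\lambda)\in\mathcal G$ is
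$$
q_{X,\lambda}(y)=\kappa\tanh(\kappa y)+i\lambda,\qquad\kappa=\kappa(X,\lambda).
$$
It has energy $\frac43\kappa^3$ and contributes a unit atom at $(X,\lambda)$ to the limit of $\nu^\varepsilon$. It is therefore invisible at the order of Theorem 1.

**Theorem 2.** *There is an integer $k_0$ with the following property. Given $M$ and a compact set $\mathcal K\subset\mathcal G$, there is $C$ such that, for small $\varepsilon$, every solution with $\mathcal E_\varepsilon(u)\le M$ satisfies $\nu_t^\varepsilon(\mathcal K)\le C$ and*
$$
\Big|\int\varphi\,d\nu_t^\varepsilon-\int\varphi\circ\Phi_t\,d\nu_0^\varepsilon\Big|\le C\varepsilon^{1/360}(1+|t|)\sup_{|t'|\le|t|}\|\varphi\circ\Phi_{t'}\|_{C^{k_0}}
$$
*for all $t\in\mathbb R$ and all smooth $\varphi$ supported in $\mathcal K$.*

The energy bound is the only hypothesis on the data. The exponent is not optimized.

For prepared data we obtain a statement about $u$ itself. Call a family $w_\varepsilon$ an *$N$-soliton state with parameters* $(X_j,\lambda_j)\in\mathcal G$ if there are centres $x_j^\varepsilon\to X_j$, with $|x_i^\varepsilon-x_j^\varepsilon|/\varepsilon\to\infty$ for $i\ne j$, and phases $\theta_j^\varepsilon$ such that
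$$
e^{-i\theta_j^\varepsilon}w_\varepsilon(x_j^\varepsilon+\varepsilon\,\cdot)\to q_{X_j,\lambda_j}\ \text{locally uniformly},\qquad\mathcal E_\varepsilon(w_\varepsilon)\to\tfrac43\sum_j\kappa_j^3,
$$
where $\kappa_j=\kappa(X_j,\lambda_j)$. No energy is left outside the cores, so, uniformly on $\mathbb R$,
$$
|w_\varepsilon|^2=\rho(x)-\sum_j\kappa_j^2\operatorname{sech}^2\big(\kappa_j(x-x_j^\varepsilon)/\varepsilon\big)+o(1).
$$
The basic example is $G_\varepsilon\prod_j\rho(X_j)^{-1/2}q_{X_j,\lambda_j}((x-x_j^\varepsilon)/\varepsilon)$.

**Theorem 3.** *Let $u_\varepsilon(0)$ be an $N$-soliton state with parameters $(X_j,\lambda_j)$. Let the times $t_\varepsilon$ be bounded or, if $V=\frac12\Omega^2x^2$, let $t_\varepsilon=o(\varepsilon^{-1/360})$. Suppose that $\Phi_{t_\varepsilon}(X_j,\lambda_j)\to(X_j',\lambda_j')$, and that $X_i'=X_j'$ only when $\lambda_i'=\lambda_j'$. Then $u_\varepsilon(t_\varepsilon)$ is an $N$-soliton state with parameters $(X_j',\lambda_j')$.*

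The last hypothesis only excludes a collision at the instant of observation. Any number of collisions may occur earlier.

After rescaling, the product ansatz of [P, CPK] for the $m$-th excited state is an $m$-soliton state with all parameters $(0,0)$. Theorem 3 shows that, for every $m$, such states remain $m$ black solitons at the centre of the trap for $o(\varepsilon^{-1/360})$ periods.

### 1.4 Method

Several ingredients are known. A potential makes the spectral parameter drift [CL]. Weyl functions and the diagonal Green's function generate local conservation laws [JM, HKV]. The density of states of the Lax operator is the expected quasiparticle density [BCM].

The difficulty is to identify the current. We do this with a virial identity for $\int f\log|a|\,\partial_\lambda\arg b\,d\lambda$, where $(a,b)^T$ is the first column of the transfer matrix across a macroscopic window. The solution is never compared with a solution of the integrable equation.

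## 2. Weyl functions

Write $z=\lambda+i\eta$. Real harmonic functions on $\mathbb C_+$ are extended evenly in $\eta$. If such a function $H$ is locally bounded up to the axis, then $\Delta H=2H_\eta|_{\eta=0+}$, as a distribution carried by $\mathbb R$. We use two standard facts.

**(T)** If $G$ is holomorphic and $|G|\le C_0\eta^{-l}$ for small $\eta>0$ above a neighbourhood of $\operatorname{supp}f$, then $|\int fG(\lambda+i0)\,d\lambda|\le CC_0\|f\|_{C^{l+1}}$. This is Stokes' formula with an almost analytic extension of $f$; see [H, §3.1].

**(S)** If a subharmonic function has modulus at most $C_0$, then on compact subsets its Riesz mass and its $W^{1,3/2}$ norm are at most $CC_0$.

### 2.1 The Lax pair

Set $(s,y)=(t,x)/\varepsilon$, $q(s,y)=u(t,x)$ and $F(y)=-\frac\varepsilon2V'(\varepsilon y)$. Then $|F'|\le C\varepsilon^2$, and $F=O(\varepsilon)$ for bounded $x$. With the notation $G^*(z)=\overline{G(\bar z)}$, put
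$$
\mathcal U=\begin{pmatrix}-iz&\bar q\\ q&iz\end{pmatrix},\quad\mathcal V=\begin{pmatrix}A&B\\ B^*&-A\end{pmatrix},\quad A=iz^2+\tfrac i2(|q|^2+V),\quad B=-z\bar q-\tfrac i2\bar q_y .
$$
Equation (1.1) is equivalent to
$$
\mathcal U_s+F\,\mathcal U_z-\mathcal V_y+[\mathcal U,\mathcal V]=0. \tag{2.1}
$$

For a window $[y_-,y_+]$ of length $\ell$, write the transfer matrix of $\psi_y=\mathcal U\psi$ as
$$
T=T(y_+,y_-)=\begin{pmatrix}a&b^*\\ b&a^*\end{pmatrix},\qquad r=\frac ba,\qquad\tilde r=\frac{b^*}a .
$$
Let $\delta_W=\int W(y)\,\delta_y\,dy$ be the derivative at $\tau=0$ under the substitution $z\to z+\tau W(y)$ in $\mathcal U$. Thus $\delta_1=\partial_z$ and $\delta_yT=T(y_+,y)\,\mathcal U_z\,T(y,y_-)$. Put $D_s=\partial_s+\delta_F$. Duhamel's formula and (2.1) give
$$
D_sT=\mathcal V(y_+)T-T\,\mathcal V(y_-). \tag{2.2}
$$

### 2.2 Estimates for arbitrary potentials

Let $q$ be bounded and $\eta>0$. For any solution, $Q=|\psi_1|^2-|\psi_2|^2$ satisfies $Q'=2\eta|\psi|^2$. So the action of $T$ on $\psi_2/\psi_1$ maps the closed unit disc into itself, onto a disc of radius $(|a|^2-|b^*|^2)^{-1}\le e^{-2\eta\ell}$. The Weyl functions
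$$
m(y_+,z)=\lim_{y_-\to-\infty}r,\qquad\tilde m(y_-,z)=\lim_{y_+\to\infty}\tilde r
$$
therefore exist, are holomorphic, and have modulus less than one. Also
$$
m_y=q+2izm-\bar qm^2. \tag{2.3}
$$
For Schwartz $q$ they are ratios of components of Jost solutions, and extend smoothly to $\eta=0$ with modulus less than one. Every estimate for $m$ has a mirror image for $\tilde m$.

**Lemma 2.1.**

(a) *We have $|m(y_+)-r|\le2e^{-2\eta\ell}$. For two potentials $q_1,q_2$,*
$$
|m_1(y)-m_2(y)|\le(2\eta)^{-1}\sup_{[y-d,y]}|q_1-q_2|+4e^{-2\eta d}.
$$

(b) *The function $p=|m|^2/(1-|m|^2)$ satisfies $\|p\|_\infty\le\|q\|_\infty/2\eta$ and $\|p\|_2\le\|q\|_2/2\eta$. Also $|m(y)|\le\int_0^\infty e^{-2\eta\xi}|q(y-\xi)|\,d\xi$.*

(c) *There is a probability measure $\varpi_y$ on $(-\infty,y)$, with $\varpi_y(-\infty,y-d)\le e^{-2\eta d}$, such that*
$$
|\delta_{y'}m(y)|\,dy'\le\frac{1-|m(y)|^2}{2\eta}\,\varpi_y(dy').
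$$

*Proof.* Take a solution with $\psi_2/\psi_1=m$, and set $\varpi_y(dy')=Q'(y')\,dy'/Q(y)$. The tail bound follows from $Q'\ge2\eta Q$. Linearizing (2.3) gives
$$
\psi_1(y)^2\,\delta m(y)=\int_{-\infty}^y\big(\psi_1^2\,\delta q-\psi_2^2\,\delta\bar q+2i\psi_1\psi_2\,\delta z\big)\,dy'.
$$
Hence $|\delta m|\le\frac{1-|m|^2}{2\eta}\int(|\delta q|+|\delta z|)\,d\varpi_y$. This proves (c). Together with the bound on the radius of the disc, it proves (a).

For (b), first truncate $q$ on the left, so that $p$ starts from zero. By (2.3),
$$
|m|'\le|q|-2\eta|m|,\qquad p'=2(1+p)\big(\operatorname{Re}(\bar qm)-2\eta p\big).
$$
These give the two pointwise bounds. Multiplying the second equation by $p/(1+p)$ and integrating gives $2\eta\int p^2\le\int|q|p$. Now remove the truncation. ∎

Define
$$
g=\frac{1-m\tilde m}{1+m\tilde m},\quad k=2zg+i\,\frac{\bar qm+q\tilde m}{1+m\tilde m},\quad\chi=\frac{\tilde m\,m_z}{1+m\tilde m},\quad\tilde\chi=\frac{m\,\tilde m_z}{1+m\tilde m}.
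$$
We have $\operatorname{Re}g=(1-|m\tilde m|^2)/|1+m\tilde m|^2>0$. The usual formula for the Green's function shows that $ig(y,z)$ is the matrix trace of the kernel of $(L-z)^{-1}$ on the diagonal, in the variable $y$. On the real axis put
$$
n_\varepsilon=\tfrac1\pi\operatorname{Re}g,\qquad j_\varepsilon=\tfrac1\pi\operatorname{Re}k,\qquad\text{so that}\quad\nu_t^\varepsilon=\varepsilon^{-1}n_\varepsilon\,dx\,d\lambda .
$$
The imaginary part of $(\bar qm+q\tilde m)(1+\overline{m\tilde m})$ is $(1-|\tilde m|^2)\operatorname{Im}(\bar qm)+(1-|m|^2)\operatorname{Im}(q\tilde m)$. Its modulus is at most $|q|(1-|m\tilde m|^2)$. Therefore
$$
|j_\varepsilon-2\lambda n_\varepsilon|\le|q|\,n_\varepsilon. \tag{2.4}
$$

Let $[W]=|W(y)|+\|W'\|_\infty/\eta$. Since $1-|m|^2\le2|1+m\tilde m|$, Lemma 2.1 gives
$$
|g|\le4(1+p),\quad|\chi|\le\frac1\eta,\quad|\delta_Wm|\le\frac{C[W](1-|m|^2)}\eta,\quad|\delta_W\chi|\le\frac{C[W]}{\eta^2}. \tag{2.5}
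$$
For the last bound, estimate $\partial_z\delta_Wm$ by Cauchy's formula on a disc of radius $\eta/2$. On that disc $1-|m|^2$ varies by a bounded factor, by the Schwarz–Pick lemma.

Let $g^{\rm w}$ denote $g$ for the potential $q\mathbf 1_{[y_-,y_+]}$. Factoring $T$ at $y$ gives
$$
\delta_y\log a=-ig^{\rm w}(y). \tag{2.6}
$$
So $\delta_{y'}g^{\rm w}(y)$ is symmetric in $(y,y')$. Letting the window grow, the same holds for $g$. By Lemma 2.1(c), both $g$ and $g^{\rm w}$ satisfy
$$
\delta_{y'}g(y)=\delta_yg(y'),\qquad|\delta_{y'}g(y)|\,dy'\le\eta^{-1}|g(y)|\,\varpi_y(dy')\quad(y'<y). \tag{2.7}
$$

### 2.3 Conservation laws

Put
$$
\mathcal R=-iz+\bar qm,\qquad\mathcal J=-A-Bm,\qquad\tilde{\mathcal J}=-A-B^*\tilde m,
$$
and let $\Gamma_\varepsilon,\Sigma_\varepsilon,\tilde\Sigma_\varepsilon$ be their real parts.

**Lemma 2.2.** *For a solution of (1.1),*
$$
D_s(\bar qm)+\partial_y\mathcal J=iF,\qquad\mathcal J-\tilde{\mathcal J}=D_s\log(1+m\tilde m),\qquad D_sg+\partial_yk=0, \tag{2.8}
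$$
$$
\partial_z\mathcal R=-ig-\partial_y\chi,\qquad\partial_z\mathcal J=-ik+D_s\chi,\qquad\partial_z\tilde{\mathcal J}=-ik-D_s\tilde\chi. \tag{2.9}
$$

*Proof.* Send one endpoint to infinity in (2.2). Its contribution to $D_sr$ or $D_s\tilde r$ is $O(|a|^{-2})$ and disappears. Hence
$$
D_sm=B^*-2Am-Bm^2,\qquad D_s\tilde m=-B+2A\tilde m+B^*\tilde m^2 .
$$
With (2.1) and (2.3), these give the first two identities of (2.8).

Let $\mathsf v=(1,m)^T$ and $\mathsf w=(1,\tilde m)/(1+m\tilde m)$, so that $\mathsf w\mathsf v=1$ and $\chi=\mathsf w\mathsf v_z$. Let $(D,Z,\zeta)$ be either $(\partial_y,\mathcal U,\mathcal R)$ or $(D_s,\mathcal V,-\mathcal J)$. Then $D\mathsf v=(Z-\zeta)\mathsf v$ and $D\mathsf w=-\mathsf w(Z-\zeta)$, so
$$
D\chi=\mathsf wZ_z\mathsf v-\zeta_z .
$$
Since $\mathsf w\,\mathcal U_z\mathsf v=-ig$ and $\mathsf w\mathcal V_z\mathsf v=ik$, the first two identities of (2.9) follow. The third follows from $\chi+\tilde\chi=\partial_z\log(1+m\tilde m)$. Differentiating the first identity of (2.8) in $z$ gives the last one. ∎

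## 3. The virial identity

Fix a window and let $I=\log|a|$. This function is harmonic in $\mathbb C_+$ and smooth up to the axis. By Gronwall's inequality and (2.6),
$$
0\le I\le\eta\ell+\int_{y_-}^{y_+}|q|\,dy,\qquad I_\eta=\int_{y_-}^{y_+}\operatorname{Re}g^{\rm w}\,dy\ge0. \tag{3.1}
$$
So its even extension is subharmonic.

For real $\lambda$ we have $T\in SU(1,1)$, that is, $|a|^2=1+|b|^2$. On this group consider the smooth one-form
$$
\Theta=I\,d\arg b=\frac I{|b|^2}\operatorname{Im}(\bar b\,db),\qquad d\Theta(\delta,\delta')=\frac{\operatorname{Im}(\overline{\delta b}\;\delta'b)}{|a|^2}.
$$
For real $f\in C_c^\infty(\mathbb R)$, define
$$
\mathcal B_f=\int f\,\Theta(\partial_\lambda T)\,d\lambda,\qquad\omega(I,S)=\int f\,(SI_\eta-IS_\eta)\big|_{\eta=0+}\,d\lambda .
$$
Let $\tilde f\in C_c^\infty(\mathbb C)$ be any even extension of $f$. For harmonic $I$ and $S$, Green's formula gives
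$$
\omega(I,S)=-\iint_{\mathbb C_+}S\,(2\nabla\tilde f\cdot\nabla I+I\Delta\tilde f),\qquad|\omega(I,S)|\le C\|I\|_{W^{1,3/2}}\|S\|_{L^3}, \tag{3.2}
$$
with norms taken on $\operatorname{supp}\tilde f$.

**Proposition 3.1.** *Let $S=-\operatorname{Re}(A+Br)|_{y_+}-\operatorname{Re}(A+B^*\tilde r)|_{y_-}$. Then*
$$
\partial_s\mathcal B_f+\delta_F\mathcal B_f=\omega(I,S)+E\big(B(y_+),r\big)+E\big(B^*(y_-),\tilde r\big), \tag{3.3}
$$
*where*
$$
E(B,r)=\int\Big(-\operatorname{Im}\big((fB)_\lambda\,r\big)+f'\frac I{e^{2I}-1}\operatorname{Im}(Br)\Big)d\lambda .
$$

*Proof.* For any variation $\delta$,
$$
\delta\mathcal B_f=\int\big(f\,d\Theta(\delta,\partial_\lambda)-f'\,\Theta(\delta)\big)\,d\lambda. \tag{3.4}
$$
Suppose $\delta T=\left(\begin{smallmatrix}A&B\\ \bar B&-A\end{smallmatrix}\right)T$ with $A$ imaginary. Put $\Psi=A+Br=\delta\log a$. From $\delta b=\bar Ba-Ab$ we compute
$$
\Theta(\delta)=-I\operatorname{Im}\Psi-\frac I{|b|^2}\operatorname{Im}(Br), \tag{3.5}
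$$
$$
d\Theta(\delta,\delta')=\operatorname{Im}\frac{A\,\delta'a+B\,\delta'b}a=\operatorname{Im}\big(\Psi\,\delta'\log a+B\,\delta'r\big). \tag{3.6}
$$
Insert these in (3.4) and integrate by parts:
$$
\delta\mathcal B_f=\int f\big(\operatorname{Re}\Psi\;\partial_\lambda\arg a-I\,\partial_\lambda\operatorname{Im}\Psi\big)\,d\lambda+E(B,r).
$$
For $\delta T=\mathcal V(y_+)T$, the Cauchy–Riemann equations turn the integral into $\omega(I,-\operatorname{Re}\Psi)$.

The other term of (2.2) is treated by transposition. Transposition replaces $b$ by $\bar b$, so it changes the sign of $\Theta$, and it turns $-T\mathcal V$ into $-\mathcal V^TT^T$. The two signs cancel. ∎

**Lemma 3.2.** *Let $\ell_q=1+\ell+\int_{y_-}^{y_+}|q|^2$. For real $W$, let $\|W\|$ be the supremum of $|W|$ on the window. Then $|\mathcal B_f|\le\ell_q\int|f|I_\eta\,d\lambda$, and*
$$
\delta_W\mathcal B_f=-\iint W(y)\operatorname{sgn}(y-y')\int f\operatorname{Im}\big(g^{\rm w}(y)g^{\rm w}(y')\big)\,d\lambda\,dy\,dy'+O\Big(\|W\|\,\ell_q\Big(\|f\|_{C^3}+\int|f'|I_\eta\Big)\Big). \tag{3.7}
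$$
*In particular, $|\mathcal B_f|\le C_f\ell_q^2$ and $|\delta_W\mathcal B_f|\le C_f\|W\|\ell_q^2$.*

*Proof.* We have $\delta_yT=YT$ with $Y=T(y_+,y)\,\mathcal U_z\,T(y_+,y)^{-1}$. This matrix has the form used above, with $A=-i\alpha$ and $|B|\le\alpha$. Write $\operatorname{Im}(Br)=\alpha|r|\tau$, where $|\tau|\le1$. By (2.6) and (3.5),
$$
\operatorname{Re}g^{\rm w}(y)=\alpha(1-|r|\tau),\qquad\Theta(\delta_y)=\frac I{|r|}\,\alpha\,(|r|-\tau).
$$
Now $\big||r|-\tau\big|\le1-|r|\tau$ and $I/|r|\le I+I/|b|^2\le I+1$. Hence $|\Theta(\delta_y)|\le\ell_q\operatorname{Re}g^{\rm w}(y)$. This bounds $\mathcal B_f$ and the term with $f'$ in (3.4).

If $y'<y$, then $\delta_{y'}Y=0$. So (3.6) and antisymmetry give
$$
d\Theta(\delta_y,\delta_{y'})=\operatorname{sgn}(y-y')\operatorname{Im}\frac{\delta_y\delta_{y'}a}a,\qquad\frac{\delta_y\delta_{y'}a}a=-g^{\rm w}(y)g^{\rm w}(y')-i\delta_{y'}g^{\rm w}(y).
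$$
The last expression is holomorphic in $\mathbb C_+$. For $\eta\le1$, Lemma 2.1(b), (2.5) and (2.7) give
$$
\int|g^{\rm w}|\,dy\le C\ell_q/\eta,\qquad\iint|\delta_{y'}g^{\rm w}(y)|\,dy\,dy'\le C\ell_q/\eta^2,
$$
with integrals over the window. Now (T) proves (3.7) and bounds its main term by $C_f\|W\|\ell_q^2$. Finally, $\int_{\operatorname{supp}f}I_\eta\le C_f\ell_q$ by (3.1) and (S). ∎

## 4. Proof of Theorem 1

### 4.1 Boundary values and uniqueness

We first record a fact about boundary values. If $n$ is admissible, then $\Gamma=|\eta|+P\gamma$ is locally bounded and $\Delta\Gamma=2\pi n$. So the local logarithmic potentials of $n$ are bounded.

Let $H$ be locally bounded, even and harmonic off the axis, with $\Delta H$ a Radon measure. By Fubini's theorem, the local logarithmic potential of $|\Delta H|$ is finite at $n$-almost every $\lambda$. At such a point, apply monotone convergence to the positive and negative parts of $\Delta H$. It shows that the vertical limit of $H$ exists and equals the limit of the radial mollifications $H_\tau$ as $\tau\to0$. The convergence is locally bounded.

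*Proof of (a).* The difference of two choices of $P\gamma$ is bounded and harmonic on $\mathbb C$, and tends to zero vertically. So it vanishes.

Given two pairs $(v,\sigma)$ and $(v',\sigma')$, let $H=P(\sigma-\sigma')$. Then $\Delta H=2\pi(v-v')n$, and $H=(v-v')\gamma$ holds $n$-a.e. on the axis. For a test function $\phi\ge0$,
$$
\iint\phi\,\Delta(H_\tau^2)\ge4\pi\int(\phi H_\tau)_\tau\,(v-v')\,dn\longrightarrow4\pi\int\phi\,(v-v')^2\gamma\,dn\ge0.
$$
So $H^2$ is bounded and subharmonic on $\mathbb C$. It is therefore constant, and hence zero. ∎

### 4.2 Proof of (b)

We use the variables $(t,x)$. By conservation of mass and energy, $u$, $|u|^2$ and $q_y=\varepsilon u_x$ are bounded in $L^\infty_tL^2_x$.

**Step 1: compactness.** For bounded $z$, the functions $\Gamma_\varepsilon$, $\Sigma_\varepsilon$ and $\tilde\Sigma_\varepsilon$ are bounded by $C(1+|u|+|\varepsilon u_x|)$. By (2.8), and (2.5) with $W=F-F(y)$,
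$$
\partial_t\Gamma_\varepsilon+\partial_x\Sigma_\varepsilon-\tfrac12V'\partial_\lambda\Gamma_\varepsilon=O(\varepsilon|u|\eta^{-2}). \tag{4.1}
$$
Pass to a subsequence such that, for every $z\in\mathbb C_+$:

- $\Gamma_\varepsilon\rightharpoonup\Gamma$ in $L^2_{\rm loc}(dx)$, locally uniformly in $t$;
- $\Sigma_\varepsilon\rightharpoonup\Sigma$ in $L^2_{\rm loc}(dt\,dx)$.

The limits are harmonic in $z$ and satisfy (4.1) with zero right side. Their suprema over bounded sets of $z$ belong to $L^2_{\rm loc}(dt\,dx)$. Also $\tilde\Sigma_\varepsilon\rightharpoonup\Sigma$. This follows from (2.8), (2.5) and the bound $\big|\log|1+m\tilde m|\big|\le C(1+p)$.

By (2.3),
$$
z\bar qm=\tfrac i2\big(|q|^2+\bar q_ym-\bar q^2m^2-\varepsilon\partial_x(\bar qm)\big). \tag{4.2}
$$
The last term tends to zero in distributions. Lemma 2.1(b) gives $|m|\le C(1+\mathcal Mu)/(1+\eta)$, where the maximal function $\mathcal Mu$ is bounded in $L^4_x$. Since
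$$
\Gamma_\varepsilon-\eta=\operatorname{Re}(\bar qm),\qquad\Sigma_\varepsilon-2\lambda\eta=\operatorname{Re}\big(z\bar qm+\tfrac i2\bar q_ym\big),
$$
there is $G\in L^{4/3}_{\rm loc}(dt\,dx)$ such that
$$
|\Gamma-\eta|+|\Sigma-2\lambda\eta|\le G(t,x)/(1+\eta).
$$
Thus $\Gamma=\eta+P\gamma$ and $\Sigma=2\lambda\eta+P\sigma$, with $\gamma,\sigma\in\mathcal A$ for almost every $(t,x)$. The stated equation for $\gamma$ follows from (4.1).

**Step 2: density and current.** On the real axis, (2.9) gives
$$
\partial_\eta\Gamma_\varepsilon=\pi n_\varepsilon+\varepsilon\partial_x\operatorname{Im}\chi,\qquad\partial_\eta\Sigma_\varepsilon=\pi j_\varepsilon-\operatorname{Im}(\varepsilon\partial_t\chi+\delta_F\chi).
$$
The terms containing $\chi$ tend to zero in distributions, by (2.5) and (T). The left sides converge because $\int fH_\eta\,d\lambda=\iint_{\mathbb C_+}H\Delta\tilde f$ for harmonic $H$. Hence
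$$
\pi n_\varepsilon\to\pi n:=1-|\partial_\lambda|\gamma\ge0,\qquad\pi j_\varepsilon\to\pi j:=2\lambda-|\partial_\lambda|\sigma .
$$
The first convergence is locally uniform in $t$. From (4.1) we get $\partial_tn+\partial_xj-\frac12V'\partial_\lambda n=0$.

For compact $K$, the Poisson formula gives $\int_Kn_\varepsilon\,d\lambda\le C_K\operatorname{Re}g(y,i)\le C_K(1+p(y,i))$. By (2.4) and Lemma 2.1(b), $j_\varepsilon^2/n_\varepsilon$ is therefore bounded in $L^1_{\rm loc}(\mathbb R^3)$. So, locally, $|\langle j,\phi\rangle|\le C\|\phi\|_{L^2(n)}$. Hence $j=vn$ with $v\in L^2_{\rm loc}(n)$.

**Step 3: closure.** Fix $0<h<1$ and use the window $\varepsilon y_\pm=x\pm h/2$. Since $u$ is bounded in $L^4$, we have $\|\varepsilon\ell_q\|_{L^2_{\rm loc}}\le C(h+\varepsilon)$. Multiply (3.3) by $\varepsilon$ and test against $\varphi\in C_c^\infty(\mathbb R^2)$. The terms $E$ are bounded by $C(|q|+|q_y|)$ at the endpoints. Lemma 3.2 then gives
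$$
\Big|\iint\varphi\;\omega(\varepsilon I,S)\,dt\,dx\Big|\le C(h^2+\varepsilon). \tag{4.3}
$$

Since $\partial_{y_+}\log a=-iz+\bar qr$, Lemma 2.1(a) gives
$$
\varepsilon I=\int_{x-h/2}^{x+h/2}\Gamma_\varepsilon\,dx'+O\big(\sqrt{\varepsilon/\eta}\big).
$$
For $\eta>0$, the integral is bounded in $H^1_{\rm loc}(dt\,dx)$ by (4.1). So $\varepsilon I$ converges strongly in $L^2_{\rm loc}$ to $\int_{x-h/2}^{x+h/2}\Gamma\,dx'$, together with its $z$-derivatives, away from the real axis. Also $S\rightharpoonup\Sigma(x+h/2)+\Sigma(x-h/2)$.

By (S), the strip $0<\eta<\eta_0$ in (3.2) contributes $O(\eta_0^{1/3})$ to (4.3), uniformly in $\varepsilon$. We may therefore pass to the limit, with $\omega$ now defined by (3.2):
$$
\Big|\iint\varphi\;\omega\Big(\frac1h\int_{x-h/2}^{x+h/2}\Gamma\,dx',\ \Sigma(x+\tfrac h2)+\Sigma(x-\tfrac h2)\Big)\,dt\,dx\Big|\le Ch .
$$
By Step 2 and (S), $\Gamma\in L^2_{\rm loc}(dt\,dx;W^{1,3/2}_{\rm loc})$. Also $\Sigma\in L^2_{\rm loc}(dt\,dx;L^3_{\rm loc})$. Translations are continuous in these spaces, so we may let $h\to0$. Using a countable dense set of functions $\tilde f$, we find that for almost every $(t,x)$
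$$
\operatorname{div}(\Gamma\nabla\Sigma-\Sigma\nabla\Gamma)=0\quad\text{in }\mathcal D'(\mathbb C).
$$

On the other hand, $\operatorname{div}(\Gamma_\tau\nabla\Sigma-\Sigma\nabla\Gamma_\tau)=\Gamma_\tau\Delta\Sigma-\Sigma\Delta\Gamma_\tau$. By §4.1 the right side tends to $2\pi(\gamma v-\sigma)n$. Hence $\sigma=v\gamma$ holds $n$-a.e.

Finally, $I\ge0$ implies $\Gamma\ge0$, so $\gamma\ge0$. Take $z=i\eta$ in (4.2), let $\varepsilon\to0$, and then let $\eta\to\infty$. Since $\eta P\gamma(i\eta)\to\frac1\pi\int\gamma\,d\lambda$, this identifies the weak limit of $|u_\varepsilon|^2$. ∎

## 5. Proof of Theorem 2

In the variable $y$, the density of $\mathcal E_\varepsilon$ is at least $\frac12|q_y|^2+\frac12(|q|^2-\rho(\varepsilon y))^2$. So $\|q\|_\infty\le C$ for all times. By Lemma 2.1 and (2.4), for bounded $z$,
$$
|1+m\tilde m|^{-1}+|g|\le C/\eta,\qquad|j_\varepsilon|\le Cn_\varepsilon .
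$$

We work on a compact rectangle $J\times K\subset\mathcal G$, which we enlarge slightly when needed. Let $\mathcal N$ be a small complex neighbourhood of $K$, symmetric about the axis. The function $\kappa=\sqrt{\rho-z^2}$ is holomorphic on $\mathcal N$, with $\operatorname{Re}\kappa\ge c>0$. For a constant potential with $|q|^2=\rho$,
$$
\bar qm=q\tilde m=\kappa+iz,\qquad\chi=\tilde\chi=\chi^0:=\tfrac12\partial_z\log\frac{2\kappa}{\kappa-iz},\qquad\operatorname{Im}\chi^0=\frac1{2\kappa}\ \text{ on }K. \tag{5.1}
$$

### 5.1 There are boundedly many states in the gap

At a given time, let $Z_\tau$ be the union of the intervals $[i,i+2]$, $i\in\mathbb Z$, that carry energy greater than $\tau^2$. There are at most $2M/\tau^2$ of them.

**Lemma 5.1.** *There is $\tau_0>0$ with the following property. Let $\tau\le\tau_0$, and consider a window in $J/\varepsilon$ of length $d\in[1,\tau/\varepsilon]$ whose interior avoids $Z_\tau$. Then $r$ and $\tilde r$ are holomorphic on $\mathcal N$, and*
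$$
\bar q(y_+)r,\ \ q(y_-)\tilde r=\kappa+iz+O(\tau+e^{-cd})\ \text{ on }\mathcal N,\qquad1-|r|^2=1-|\tilde r|^2\le Ce^{-cd}\ \text{ on }K.
$$
*Here $\kappa$ may be evaluated at any point of the window.*

*Proof.* Freeze $\rho$ at that point. On the window $q=|q|e^{i\theta}$, where $|q|=\sqrt\rho+O(\tau)$ and $\theta'$ has $L^1$ norm $O(\tau)$ on unit intervals. As a function of the right endpoint, $\mu=e^{-i\theta}r$ solves
$$
\mu'=|q|(1-\mu^2)+i(2z-\theta')\mu,\qquad\mu(y_-)=0 .
$$
When $|q|=\sqrt\rho$ and $\theta'=0$, the solution is $\sqrt\rho/(\kappa\coth\kappa(y-y_-)-iz)$. It is bounded for $z\in\mathcal N$. It converges exponentially to $(\kappa+iz)/\sqrt\rho$, where the linearized coefficient is $-2\kappa$.

Variation of constants and a continuity argument show that the perturbed solution exists and stays within $O(\tau)$ of this one. For real $z$ we have $(\log(1-|r|^2))'=-2|q|\operatorname{Re}\mu$, which gives the last bound. The argument for $\tilde r$ is symmetric. ∎

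For $y\in J/\varepsilon$, let $d(y)=1+\min(\operatorname{dist}(y,Z_{\tau_0}),c/\varepsilon)$. When working with $g^{\rm w}$, add the two endpoints of the window to $Z_{\tau_0}$. In both cases $\int_{J/\varepsilon}d^{-2}\,dy\le C$.

**Lemma 5.2.** *We have*
$$
\int_Kn_\varepsilon\,d\lambda\le Cd(y)^{-2},\qquad\text{hence}\qquad\nu_t^\varepsilon(J\times K)\le C. \tag{5.2}
$$
*For windows in $J/\varepsilon$ with $\ell\ge1$, and $f$ supported in $K$,*
$$
\int_KI_\eta\,d\lambda\le C,\qquad|\mathcal B_f|\le C_f\,\ell,\qquad|\delta_W\mathcal B_f|\le C_f\,\ell\,\|W\|. \tag{5.3}
$$

*Proof.* If $d=d(y)$ exceeds a large constant, let $\hat g=(1-r\tilde r)/(1+r\tilde r)$, where $r$ belongs to $[y-d+1,y]$ and $\tilde r$ to $[y,y+d-1]$. Otherwise let $\hat g=0$.

By Lemma 5.1, with $\tau_0$ decreased if necessary, the denominator is close to $2\kappa/(\kappa-iz)$. So $\hat g$ is holomorphic and bounded on $\mathcal N$, and $\operatorname{Re}\hat g=O(d^{-2})$ on $K$. By Lemma 2.1(a), $g-\hat g=O(\eta^{-3}d^{-2})$. The same holds for $g^{\rm w}$. Now (T) gives, for both functions,
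$$
\int f\operatorname{Re}g(y)\,d\lambda=O\big(d(y)^{-2}\big),\qquad\int f\operatorname{Im}\big(g(y)g(y')\big)\,d\lambda=O\big(d(y)^{-2}+d(y')^{-2}\big).
$$
Conclude using $\operatorname{Re}g\ge0$, (3.1) and Lemma 3.2. ∎

### 5.2 The velocity

**Proposition 5.3.** *There is an integer $k_1$ such that, for $\varphi\in C_c^\infty((t_0-1,t_0+1)\times J)$ and $f\in C_c^\infty(K)$, uniformly in $t_0$,*
$$
\Big|\iiint\varphi f\kappa\,(j_\varepsilon-\lambda n_\varepsilon)\,d\lambda\,dx\,dt\Big|\le C\varepsilon^{1+1/180}\|\varphi\|_{C^1}\|f\|_{C^{k_1}}.
$$

*Proof.* Normalize both norms to one. We use (3.3) with
$$
h=\varepsilon^{1/60},\qquad\ell=h/\varepsilon,\qquad\varepsilon y_\pm=x\pm h/2 .
$$
Subscripts $\pm$ denote values at $x\pm h/2$. Let $\langle\cdot\rangle$ denote the integral over $(t_0-1,t_0+1)\times J$. Write $X\approx Y$ if $\langle\varphi(X-Y)\rangle=O(h^{4/3})$.

**Step 1: the left side of (3.3).** Let $\tau=h^{1/3}$. At each time, the window meets $Z_\tau$ only for $x$ in a set of measure $O(h\tau^{-2})=O(\tau)$. For the other windows, Lemma 5.1 and Cauchy's estimate give
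$$
\partial_\lambda\arg b=\tfrac12\partial_\lambda\arg(r/\tilde r)=O(\tau).
$$
With $I\le C\ell$ and (5.3), it follows that $\langle|\mathcal B_f|+|\mathcal B_{f'}|\rangle\le C\tau\ell$.

We have $\delta_1\mathcal B_f=-\mathcal B_{f'}$, and $F$ varies by $O(\varepsilon h)$ across the window. So (5.3) gives $\delta_F\mathcal B_f=-F(y)\mathcal B_{f'}+O(h^2)$. Integrating by parts in time, and using $\varepsilon\tau\ell=h^{4/3}$, we obtain
$$
\partial_s\mathcal B_f+\delta_F\mathcal B_f\approx0. \tag{5.4}
$$

**Step 2: the endpoints usually see the background.** Let $d_1=\varepsilon^{-1/10}$. Call $y$ *quiet* if $[y-d_1,y+d_1]$ carries energy at most $\varepsilon^{1/2}$. At each time the other points have $y$-measure $O(\varepsilon^{-3/5})$.

On the interval around a quiet point, $q$ is within $O(\varepsilon^{1/5})$ of a constant of modulus $\sqrt{\rho(\varepsilon y)}$. By Lemma 2.1(a), the Weyl functions at that point are within $O(\varepsilon^{1/10}/\eta)$ of those of the constant. Put
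$$
\beta=\varepsilon^{1/10}+\mathbf 1\{y_+\text{ or }y_-\text{ is not quiet}\}+|q_y(y_+)|+|q_y(y_-)|.
$$
Then $\langle\beta^2\rangle\le C\varepsilon^{1/5}$, so
$$
\langle\beta^{1/3}+\beta+\beta^2\rangle\le Ch^2 .
$$
At the endpoints, on $\mathcal N\cap\mathbb C_+$, (5.1) and Cauchy's estimate give
$$
\bar qm,\ q\tilde m=\kappa_\pm+iz+O\big(\min(1,\beta/\eta)\big),\qquad\chi,\ \tilde\chi=\chi^0_\pm+O(\beta\eta^{-3}). \tag{5.5}
$$
The same estimates hold with $r$ in place of $m(y_+)$, or $\tilde r$ in place of $\tilde m(y_-)$.

**Step 3: Riesz decomposition.** Take $\tilde f$ supported in $\mathcal N$, and an even cutoff $\zeta\in C_c^\infty(\mathcal N)$ equal to one near $K\cup\operatorname{supp}\tilde f$. On that set write $I=H+\Lambda$, where
$$
\Lambda(z)=\frac1\pi\int\log|z-\mu|\,\zeta(\mu)I_\eta(\mu)\,d\mu,\qquad H=\frac1{2\pi}\log|\cdot|*\big(2\operatorname{div}(I\nabla\zeta)-I\Delta\zeta\big).
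$$
By (5.3), $\Lambda$ is bounded in $W^{1,3/2}(\mathcal N)$ and in $L^1(K)$. The function $H$ is even and harmonic near $K$. The linear map $I\mapsto H$ is bounded from $L^1(\mathcal N)$ to every $C^l(K)$, and it fixes harmonic functions. We claim that
$$
\|H-\ell\kappa(x,\cdot)\|_{C^l(K)}\le C\ell h,\qquad\|\partial_sH\|_{C^l(K)}\le C(1+\beta). \tag{5.6}
$$

For the first bound, integrate $\partial_{y_+}I=\eta+\operatorname{Re}(\bar qr)$ across the window. At quiet points farther than $d_1$ from $y_-$, the integrand is $\operatorname{Re}\kappa(x,z)+O(h+\min(1,\varepsilon^{1/10}/\eta))$. The remaining points have measure $O(\varepsilon^{-3/5})=O(\ell h)$. So $\|I-\ell\operatorname{Re}\kappa\|_{L^1(\mathcal N)}\le C\ell h$.

For the second bound, (2.2) and (2.6) give
$$
|\partial_sI|\le C(1+\beta)+C\varepsilon\int_{y_-}^{y_+}|g^{\rm w}|\,dy .
$$
Since $\operatorname{Re}g^{\rm w}\ge0$ and $|g^{\rm w}(y,i)|\le C$, the Herglotz representation bounds $g^{\rm w}(y,\cdot)$ in $L^1(\mathcal N\cap\mathbb C_+)$. This proves (5.6).

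Since $H_\eta=0$ on $K$, we have
$$
\omega(I,S)=\omega(\Lambda,S)-\int fHS_\eta\,d\lambda. \tag{5.7}
$$

**Step 4: the terms $E$.** On $K$ we have $I\ge c\ell-|\Lambda|$. By Chebyshev's inequality, $\int_KI(e^{2I}-1)^{-1}d\lambda\le C/\ell$. By (5.5) and (T), each term $E$ therefore equals $\int(\lambda f)'\lambda\,d\lambda+O(\beta)$. Thus
$$
E\big(B(y_+),r\big)+E\big(B^*(y_-),\tilde r\big)\approx-2\int\lambda f\,d\lambda. \tag{5.8}
$$

**Step 5: the term $\omega(\Lambda,S)$.** The function $S^0=\operatorname{Re}(z\kappa_++z\kappa_-)$ is even and harmonic on $\mathcal N$. By (5.5), $\|S-S^0\|_{L^3(\mathcal N)}\le C(\beta^{1/3}+\beta)$. So (3.2) gives
$$
\omega(\Lambda,S)\approx\omega(\Lambda,S^0)=\int f\lambda(\kappa_++\kappa_-)I_\eta\,d\lambda .
$$
Applying $T$ to $(1,m(y_-))^T$ shows that $\log a=\int_{y_-}^{y_+}\mathcal R\,dy'-\log(1+\tilde r\,m(y_-))$. By (2.9) and (5.5),
$$
\partial_z\log a=-i\int_{y_-}^{y_+}g\,dy'-\chi_+^0-\chi_-^0+O(\beta\eta^{-3}).
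$$
So, when tested against smooth functions on $K$,
$$
I_\eta=\pi\int_{y_-}^{y_+}n_\varepsilon\,dy'+\frac1{2\kappa_+}+\frac1{2\kappa_-}+O(\beta).
$$
Now $(\kappa_++\kappa_-)^2/(2\kappa_+\kappa_-)=2+O(h^2)$. Also $\langle\int_Kn_\varepsilon\,d\lambda\rangle\le C\varepsilon$ by (5.2), so shifting the argument of $\varphi$ or $\kappa$ by $O(h)$ in the term with $n_\varepsilon$ costs $O(\ell h\varepsilon)=O(h^2)$. Therefore
$$
\omega(\Lambda,S)\approx2\pi\ell\int f\kappa\lambda\,n_\varepsilon\,d\lambda+2\int\lambda f\,d\lambda. \tag{5.9}
$$

**Step 6: the term $\int fHS_\eta$.** Replace $r$ and $\tilde r$ by $m(y_+)$ and $\tilde m(y_-)$. The differences are $O(\ell^{-2}\eta^{-2})$, so by (T) this costs $O((1+\beta)/\ell)$. By (2.9), $S_\eta$ is then replaced by
$$
\pi j_\varepsilon(y_+)+\pi j_\varepsilon(y_-)-\operatorname{Im}(\partial_s\Xi+\delta_F\Xi),\qquad\Xi=\chi(y_+)-\tilde\chi(y_-).
$$
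By (5.5), $\Xi=\Xi^0+O(\beta\eta^{-3})$, where $\Xi^0=\chi^0_+-\chi^0_-=O(h)$ does not depend on time. Using (5.6) and (T),
$$
\Big\langle\varphi\int fH\,\partial_s\Xi\,d\lambda\Big\rangle=-\Big\langle\int f\,\partial_s(\varphi H)\,(\Xi-\Xi^0)\,d\lambda\Big\rangle=O\big(\langle(1+\beta)\beta\rangle\big)=O(h^2).
$$
By (2.5),
$$
\delta_F\Xi=F(y)\,\partial_z\Xi+O(\varepsilon h\eta^{-3})=O\big(\varepsilon(h+\beta)\eta^{-4}\big).
$$
Since $H=O(\ell)$ in $C^l(K)$, this term contributes $O(h^2)$ as well.

In the terms with $j_\varepsilon$, use $|j_\varepsilon|\le Cn_\varepsilon$ and (5.6), and shift as in Step 5. We obtain
$$
\int fHS_\eta\,d\lambda\approx2\pi\ell\int f\kappa\,j_\varepsilon\,d\lambda. \tag{5.10}
$$

Insert (5.4) and (5.7)–(5.10) in (3.3). The terms $2\int\lambda f$ cancel, and we are left with
$$
\ell\int f\kappa\,(j_\varepsilon-\lambda n_\varepsilon)\,d\lambda\approx0 .
$$
Since $h^{4/3}/\ell=\varepsilon^{1+1/180}$, the proposition follows. ∎

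### 5.3 The acceleration, and the end of the proof

By (2.8),
$$
\partial_tg+\partial_xk-\tfrac12V'\partial_zg=-\varepsilon^{-1}\int\big(F(y')-F(y)\big)\,\delta_{y'}g(y)\,dy' .
$$
Integrate against $\varphi(x)\,dx$, with $\varphi\in C_c^\infty(J)$. By the symmetry in (2.7), the right side becomes
$$
\iint_{y'<y}\big(\varphi(\varepsilon y)-\varphi(\varepsilon y')\big)\big(F(y)-F(y')\big)\,\delta_{y'}g(y)\,dy'\,dy .
$$
The product of the two differences is $O(\varepsilon^3|y-y'|^2)$, and it vanishes unless $y$ or $y'$ lies in $J/\varepsilon$. By (2.7) and the tail bound for $\varpi_y$, the integral is $O(\varepsilon^2\eta^{-5})$.

Apply (T). A partition of unity and a Fourier expansion in $\lambda$ extend this estimate, and Proposition 5.3, from products to general test functions. So for $\phi(t,x,\lambda)$ supported in a fixed compact subset of $\mathcal G$, and $k_0$ large enough,
$$
\frac d{dt}\int\phi\,d\nu_t^\varepsilon=\int\big(\phi_t+\lambda\phi_x-\tfrac12V'\phi_\lambda\big)\,d\nu_t^\varepsilon+\frac1\varepsilon\iint\phi_x\,(j_\varepsilon-\lambda n_\varepsilon)\,dx\,d\lambda+O\big(\varepsilon\|\phi\|_{C^{k_0}}\big).
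$$

Now let $\varphi(x,\lambda)$ be as in Theorem 2, and take $\phi=\varphi\circ\Phi_{t_1-t}$ for $t$ between $0$ and $t_1$. Its support stays in a compact subset of $\mathcal G$, and the first term on the right vanishes. Normalize $\sup_t\|\phi(t)\|_{C^{k_0}}=1$.

By (5.2), the second term is $O(1)$ at each time. Use this bound within distance $\delta$ of the two ends of the time interval. On the rest, use Proposition 5.3 with a partition of unity in time. The total error is at most
$$
C\delta+C\varepsilon^{1/180}(\delta^{-1}+|t_1|).
$$
Choosing $\delta=\varepsilon^{1/360}$ proves Theorem 2. ∎

## 6. Proof of Theorem 3

Write $L_q$ for the Lax operator in the variable $y$. The next lemma is a form of the Zakharov–Shabat trace inequality [ZS]. We prove it by double commutation (see [Te]), so that no decay beyond finite energy is needed.

**Lemma 6.1.** *Let $\rho>0$ be constant, and suppose*
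$$
E_\rho(q)=\tfrac12\int\big(|q'|^2+(|q|^2-\rho)^2\big)\,dy<\infty .
$$
*If $L_q$ has an eigenvalue $\lambda$ with $\kappa^2=\rho-\lambda^2>0$, then $E_\rho(q)\ge\frac43\kappa^3$. Equality holds only if $q=\kappa\tanh(\kappa y)+i\lambda$, up to translation and a constant phase.*

*Proof.* Let $\psi$ be the eigenfunction. Since $Q$ is constant, $|\psi_1|=|\psi_2|$. Near $-\infty$, write $q=|q|e^{i\theta}$ and $\psi_2/\psi_1=e^{i(\theta+\alpha)}$. Then
$$
\alpha'=2\lambda-2|q|\sin\alpha-\theta',\qquad(\log|\psi|^2)'=2|q|\cos\alpha .
$$
Here $|q|\to\sqrt\rho$, and $\theta'\to0$ in $L^1$ on unit intervals. So $\alpha$ tends to an equilibrium of the limiting scalar equation. The condition $\psi\in L^2$ selects $\sqrt\rho\,e^{i\alpha}\to\kappa+i\lambda$.

Set
$$
w=-\frac{2\psi_2\bar\psi_1}{\int_{-\infty}^y|\psi|^2},\qquad\varrho=|w|,\qquad\hat q=q+w,\qquad\xi=q+\hat q .
$$
Then $w'=-\varrho\xi+2i\lambda w$, and $\varrho'=-\operatorname{Re}(\bar w\xi)=|q|^2-|\hat q|^2$. These relations give
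$$
|\hat q'|^2+(|\hat q|^2-\rho)^2-|q'|^2-(|q|^2-\rho)^2=\Big(-\tfrac12\varrho|\xi|^2+2\lambda\operatorname{Im}(\bar w\xi)+(2\rho-4\lambda^2)\varrho-\tfrac16\varrho^3\Big)'.
$$
At $+\infty$ we have $\varrho\to0$, so the bracket tends to $0$. At $-\infty$ we have $\varrho\to2\kappa$ and $\bar w\xi\to4i\kappa\lambda$, so the bracket tends to $\frac83\kappa^3$. Hence
$$
E_\rho(q)=E_\rho(\hat q)+\tfrac43\kappa^3 .
$$

In the case of equality, we may rotate the phase so that $\hat q\equiv\sqrt\rho$. With $w=\varrho e^{i\vartheta}$,
$$
\vartheta'=2\sqrt\rho\sin\vartheta+2\lambda,\qquad\varrho'=\varrho\,(\varrho-2\sqrt\rho\cos\vartheta).
$$
Unless $\sqrt\rho\,e^{i\vartheta}\equiv\kappa-i\lambda$, the angle tends at $+\infty$ to the equilibrium with $\cos\vartheta<0$. That contradicts $\varrho\to0$. So $\vartheta$ is constant, $\varrho=\kappa(1-\tanh\kappa(y-y_0))$, and $q=e^{i\vartheta}(\kappa+i\lambda-\varrho)$. ∎

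**Profiles.** Consider any sequence with $\mathcal E_\varepsilon\le M$, written as $q_\varepsilon$ in the variable $y$, and a rectangle $J\times K\subset\mathcal G$. Along a subsequence, the part of $Z_{\tau_0}$ over a neighbourhood of $J$ stays within bounded distance of finitely many points $y_i^\varepsilon$ whose mutual distances diverge. We may assume that
$$
\varepsilon y_i^\varepsilon\to X^i,\qquad q_\varepsilon(y_i^\varepsilon+\cdot)\to q^i\ \text{ locally uniformly}.
$$
By Lemma 2.1(a), the functions $g$ converge near each $y_i^\varepsilon$. They are bounded by $C/\eta$, so their boundary values converge in distributions. By (5.2), the mass of $\nu^\varepsilon$ in $J\times K$ at $y$-distance more than $R$ from all the $y_i^\varepsilon$ is $O(R^{-1}+\varepsilon)$. Therefore, for test functions supported inside $J\times K$,
$$
\int\varphi f\,d\nu^\varepsilon\to\sum_i\varphi(X^i)\operatorname{Tr}f(L_{q^i}). \tag{6.1}
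$$
The traces are finite, so the spectrum of $L_{q^i}$ inside $K$ is discrete. The eigenvalues are simple, because the Wronskian of two $L^2$ solutions vanishes.

**Conclusion.** The operator of $q_{X,\lambda}$ has the eigenfunction $\operatorname{sech}(\kappa y)(1,-1)^T$, with eigenvalue $\lambda$. We may include the initial soliton centres among the profile points. Then (6.1) shows that every limit of $\nu_0^\varepsilon$ on $\mathcal G$ dominates $\sum_j\delta_{(X_j,\lambda_j)}$.

Along a subsequence, $\Phi_{t_\varepsilon}$ converges smoothly, because either $t_\varepsilon$ is bounded or the flow is linear and periodic. In both cases the error in Theorem 2 tends to zero. So every limit of $\nu^\varepsilon_{t_\varepsilon}$ dominates $\sum_j\delta_{(X_j',\lambda_j')}$.

Apply (6.1) at time $t_\varepsilon$. Since the eigenvalues are simple, a parameter repeated $l$ times yields $l$ different profiles. By hypothesis, different parameters have different positions. So there are $N$ mutually diverging profiles $q^j$, located at $X_j'$, with eigenvalues $\lambda_j'$.

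The flow preserves $\kappa$. Lemma 6.1, lower semicontinuity and conservation of $\mathcal E_\varepsilon$ give
$$
\tfrac43\sum_j\kappa_j^3\le\sum_jE_{\rho(X_j')}(q^j)\le\lim\mathcal E_\varepsilon(u_\varepsilon(t_\varepsilon))=\tfrac43\sum_j\kappa_j^3 .
$$
So equality holds in Lemma 6.1 for every $j$, and $q^j$ equals $q_{X_j',\lambda_j'}$ up to translation and phase. Every subsequence thus has a further subsequence that is an $N$-soliton state with these parameters. Hence the whole family is one. ∎

## References

- [A] A. Aggarwal, *Effective velocities in the Toda lattice*, arXiv:2503.11407.
- [BA] Th. Busch, J. R. Anglin, Phys. Rev. Lett. 84 (2000), 2298.
- [BCDF] B. Bertini, M. Collura, J. De Nardis, M. Fagotti, Phys. Rev. Lett. 117 (2016), 207201.
- [BCM] V. B. Bulchandani, X. Cao, J. E. Moore, J. Phys. A 52 (2019), 33LT01.
- [BDS] C. Boldrighini, R. L. Dobrushin, Yu. M. Sukhov, J. Stat. Phys. 31 (1983), 577.
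- [BGS] F. Béthuel, P. Gravejat, D. Smets, Ann. Sci. Éc. Norm. Supér. 48 (2015), 1327.
- [BJ] J. C. Bronski, R. L. Jerrard, Math. Res. Lett. 7 (2000), 329.
- [Ca1] R. Carles, Comm. Math. Phys. 269 (2007), 195.
- [Ca2] R. Carles, Commun. Math. Sci. 9 (2011), 937.
- [CDY] O. A. Castro-Alvaredo, B. Doyon, T. Yoshimura, Phys. Rev. X 6 (2016), 041065.
- [CL] H.-H. Chen, C.-S. Liu, Phys. Rev. Lett. 37 (1976), 693.
- [CPK] M. Coles, D. E. Pelinovsky, P. G. Kevrekidis, *Excited states in the Thomas–Fermi limit: a variational approach*, arXiv:0910.5249.
- [CS] D. A. Croydon, M. Sasada, Comm. Math. Phys. 383 (2021), 427.
- [D] B. Doyon, *Where solitons are in a KdV soliton gas*, arXiv:2605.18093.
- [DBDM] G. Del Vecchio Del Vecchio, A. Bastianello, A. De Luca, G. Mussardo, SciPost Phys. 9 (2020), 002.
- [DY] B. Doyon, T. Yoshimura, SciPost Phys. 2 (2017), 014.
- [E] G. A. El, *The thermodynamic limit of the Whitham equations*, Phys. Lett. A 311 (2003), 374.
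- [G] E. Grenier, Proc. Amer. Math. Soc. 126 (1998), 523.
- [H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
- [HKV] B. Harrop-Griffiths, R. Killip, M. Vişan, Forum Math. Pi 12 (2024), e6.
- [HM] J. Holmer, N. Malik, *Effective dynamics of gray solitons in a slowly varying momentum field*, arXiv:2611.40193.
- [JLM] S. Jin, C. D. Levermore, D. W. McLaughlin, Comm. Pure Appl. Math. 52 (1999), 613.
- [JM] R. Johnson, J. Moser, Comm. Math. Phys. 84 (1982), 403.
- [KP] V. V. Konotop, L. Pitaevskii, Phys. Rev. Lett. 93 (2004), 240403.
- [P] D. Pelinovsky, *Asymptotic properties of excited states in the Thomas–Fermi limit*, arXiv:0911.4737.
- [T] *Hydrodynamic limit of the Toda lattice*, arXiv:2611.23805.
- [Te] G. Teschl, Proc. Amer. Math. Soc. 126 (1998), 2873.
- [ZS] V. E. Zakharov, A. B. Shabat, Sov. Phys. JETP 37 (1973), 823.
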